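\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\l{\lambda}
\def\g{\gamma}
\def\de{\delta}
\def\a{\alpha}
\def\b{\beta}
\def\th{\theta}
\newcommand{\co}{\operatorname{co}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[A dimension-free inverse theorem]{A dimension-free inverse theorem for the concentration and Brunn--Minkowski inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the sets $E\subset\R^n$ having the volume of a convex body $B$, the body itself minimizes $|E+rB|$ for every $r>0$. We prove an inverse theorem for this inequality which holds for deficits of any size, with constants independent of $n$ and of $B$. If $|E+B|\le K|2B|$, then one translate of $(1+\e)B$ contains a fraction $K^{-C/\e^2}$ of $E$, and polynomially many such translates cover most of $E$. More generally, two arbitrary compact sets that come within a factor $K$ of equality in the Brunn--Minkowski inequality have polynomially large subsets whose convex hulls agree up to a translation and a factor $1+\e$. The polynomial dependence on $K$ and the dilation by $1+\e$ are both necessary.
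\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Figalli, Maggi and Mooney \cite{FMM} proved that the deficit in the Euclidean concentration inequality controls the square of the Fraenkel asymmetry. The same is now known when the ball is replaced by any convex body \cite{BJ}, and for the Brunn--Minkowski inequality between arbitrary sets \cite{FHT}. These theorems settle the perturbative problem in a fixed dimension. Their constants depend on $n$, and they carry information only when the deficit is small in terms of $n$.

Concentration, however, is mostly used in high dimension, where volumes are seldom known to better than a constant factor. Eldan and Klartag \cite{EK} drew attention to this gap. They asked what can be deduced from a hypothesis such as
\begin{equation}\label{five}
 |A|=|B|=1\,,\qquad \Big|\frac{A+B}2\Big|\le 5\,,
\end{equation}
when $n$ is large, and for convex $A$ and $B$ they obtained estimates on moments and transport distances. For general sets, additive combinatorics supplies theorems that allow large deficits, starting with Ruzsa's covering lemma \cite{Ruzsa}. Under \eqref{five} the doubling constant is $5\cdot2^n$, so these theorems lose factors which are at least exponential in $n$.

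Our aim is a structure theorem under hypotheses like \eqref{five}, for arbitrary sets, in which the dimension does not appear at all. The asymmetry cannot serve for this purpose: two boxes satisfying \eqref{five} may be almost disjoint however they are translated (Remark \ref{rem:boxes}). It turns out that this obstruction disappears as soon as one allows an arbitrarily small dilation.

\subsection{Statement of the main theorems}
We write $|\cdot|$ for outer Lebesgue measure and $\co$ for the convex hull. A convex body is a compact convex set with non-empty interior. If $B\subset\R^n$ is a convex body and $E$ is measurable with $|E|=|B|$, the {\it concentration inequality} reads
\[
 |E+rB|\ge|(1+r)B|\qquad\forall\,r>0\,.
\]
We measure its deficit by
\[
 \de_r(E,B):=\frac{(1+r)^2}{r}\,\log\frac{|E+rB|}{|(1+r)B|}\,.
\]
When $B$ is the unit ball, this is at most four times the deficit used in \cite{FMM}. The largest fraction of a set $F$, with $0<|F|<\infty$, that fits into a translate of a convex body $D$ is denoted by
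\[
 Q_F(D):=\max_{x\in\R^n}\frac{|F\cap(x+D)|}{|F|}\,.
\]
Throughout the paper $C_0:=80000$. We have not tried to optimize this number.

\begin{thm}\label{main}
Let $n\ge1$, let $B\subset\R^n$ be a convex body, and let $E\subset\R^n$ be measurable with $|E|=|B|$. Then
\begin{equation}\label{main ineq}
 Q_E\big((1+\e)B\big)\ge\exp\Big(-\frac{C_0}{\e^2}\,\de_r(E,B)\Big)\qquad\forall\,r>0\,,\ \e\in(0,1]\,.
\end{equation}
\end{thm}

For small deficits, \eqref{main ineq} says that the part of $E$ lying outside a translate of $(1+\e)B$ has volume at most $C_0\,\e^{-2}\de_r(E,B)\,|E|$. For large deficits it gives a bound which is polynomial in $|E+rB|/|(1+r)B|$.

Theorem \ref{main} follows from a result in which neither set is convex and the volumes need not agree. For $t\in(0,1)$ and $s:=1-t$, the Brunn--Minkowski inequality implies
\begin{equation}\label{BM}
 |sA+tB|\ge|A|^s\,|B|^t\,,
\end{equation}
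and we set
\[
 \Delta_t(A,B):=\frac1{st}\,\log\frac{|sA+tB|}{|A|^s\,|B|^t}\,.
\]
In the setting of Theorem \ref{main} we have $\de_r(E,B)=\Delta_t(E,B)$ with $t=r/(1+r)$.

\begin{thm}\label{two}
Let $A,B\subset\R^n$ be compact sets of positive measure, let $t\in(0,1)$ and $\e\in(0,1]$. There are compact sets $A'\subset A$ and $B'\subset B$, with barycenters $a$ and $b$, such that
\begin{equation}\label{large}
 \frac{|A'|}{|A|}\,\frac{|B'|}{|B|}\ge\exp\Big(-\frac{C_0}{\e^2}\,\Delta_t(A,B)\Big)
\end{equation}
and
\begin{equation}\label{hulls}
 \frac1{1+\e}\,\big(\co(B')-b\big)\subset\co(A')-a\subset(1+\e)\,\big(\co(B')-b\big)\,.
\end{equation}
Up to null sets, $A'$ and $B'$ are the intersections of $A$ and $B$ with convex sets.
\end{thm}

We record three consequences. The first is a covering lemma. Under the same hypothesis, Ruzsa's lemma covers $E$ by $2^nK$ translates of $B-B$.

\begin{cor}\label{cor:cover}
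Let $B$ be a convex body and let $E$ be measurable, with $|E|=|B|$ and $|E+B|\le K\,2^n|B|$. For all $\e\in(0,1]$ and $\eta\in(0,1)$, all of $E$ except for a set of volume at most $\eta|E|$ is covered by at most $(K/\eta)^{4C_0/\e^2}$ translates of $(1+\e)B$.
\end{cor}

The second is the limit case $r\to0^+$. It concerns the Wulff inequality $P_B(E)\ge n|E|$ for $|E|=|B|$, where $P_B(E):=\int_{\partial^*E}h_B(\nu_E)\,d\mathcal H^{n-1}$ and $h_B$ is the support function of $B$.

\begin{cor}\label{cor:wulff}
If $B$ is a convex body and $E$ is a set of finite perimeter with $|E|=|B|$, then for every $\e\in(0,1]$
\[
 Q_E\big((1+\e)B\big)\ge\exp\Big(-\frac{C_0}{\e^2}\Big(\frac{P_B(E)}{|E|}-n\Big)\Big)\,.
\]
\end{cor}

The third shows that, under \eqref{five}, the two sets are comparably concentrated in every norm.

\begin{cor}\label{cor:norms}
Let $A,B\subset\R^n$ be compact sets of positive measure such that $|(A+B)/2|\le K\sqrt{|A|\,|B|}$. Then, for every convex body $D$ and every $\e\in(0,1]$,
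\begin{equation}\label{Qcomp}
 Q_A\big((1+\e)D\big)\ge\big(Q_B(D)/K^2\big)^{2C_0/\e^2}\,.
\end{equation}
If moreover $A$ and $B$ are convex with barycenters at the origin, then for every norm $\|\cdot\|$ on $\R^n$, with a universal constant $C$,
\begin{equation}\label{normcomp}
 \frac1{|A|}\int_A\|x\|\,dx\le(2K)^C\,\frac1{|B|}\int_B\|y\|\,dy\,.
\end{equation}
\end{cor}

\begin{rem}\label{rem:boxes}
The dependence of \eqref{main ineq} on the deficit and on $r$ is optimal, and the dilation cannot be removed. For $\rho>1$ and $2k\le n$, take
\[
 B=[0,1]^n\,,\qquad E=[0,\rho]^k\times[0,1/\rho]^k\times[0,1]^{n-2k}\,.
\]
Then
\[
 \de_r(E,B)=\frac{(1+r)^2}r\,k\,\log\Big(1+\frac r{(1+r)^2}\,\frac{(\rho-1)^2}\rho\Big)\le k\,\frac{(\rho-1)^2}\rho\,,
\]
while $Q_E((1+\e)B)=((1+\e)/\rho)^k$ whenever $1\le1+\e\le\rho$. The choice $\rho=(1+\e)^2$ gives $\de_r(E,B)\le4k\e^2$, and so, for every $r>0$,
\[
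 Q_E\big((1+\e)B\big)\le e^{-k\e/2}\le\exp\Big(-\frac{\de_r(E,B)}{8\e}\Big)\,.
\]
The choice $\rho=1+k^{-1/2}$ gives $\de_r(E,B)\le1$ and $Q_E(B)\le e^{-\sqrt k/2}$. Thus the best power of $1/\e$ in \eqref{main ineq} lies between $1$ and $2$. We do not determine it.
\end{rem}

\begin{rem}
The exceptional set in Corollary \ref{cor:cover} is needed. If $E$ is the union of $B$ and of $2^n$ points far from $B$ and from each other, then $K=2$, but at least $2^n$ translates of $2B$ are required to cover $E$.
\end{rem}

\begin{rem}\label{rem:ap}
Theorem \ref{two} concerns the relative position of the two sets. It does not assert that $A'$ fills a definite part of its convex hull, and no such statement is true for large deficits. For instance, the set $A=B=\{1,\dots,m\}+[0,\sigma]\subset\R$ with $\sigma<1/2$ satisfies $|(A+B)/2|<2|A|$. Any subset of measure $c|A|=cm\sigma$ has a convex hull of length at least $cm-1$, and $\sigma$ may be arbitrarily small.
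\end{rem}

\subsection{Relations with other stability problems}
Sharp estimates for the asymmetry were obtained in \cite{FMP} for the Wulff inequality and for pairs of convex bodies. The case of one convex set was treated in \cite{CM}, and then with the sharp exponent in \cite{FMM,BJ}. For two arbitrary sets, the qualitative theorem of \cite{Christ} was made quantitative in \cite{FJ} and sharp in \cite{FHT}. Our results complement these. In a fixed dimension, and as the deficit tends to zero, they do not recover the sharp quadratic rate. On the other hand they need no smallness assumption, and they are uniform in $n$.

The closest earlier work is that of Eldan and Klartag \cite{EK}. For convex bodies as in Corollary \ref{cor:norms}, they compare the averages of the inertia form and bound the quadratic Wasserstein distance. Their bounds improve with the dimension, and are tied to the thin-shell parameter. They also compare the variances in each direction \cite[Corollary 2.4]{EK}, which is the analogue of \eqref{normcomp} for seminorms of rank one. Theorem \ref{two} removes the convexity assumption and gives conclusions of a different kind, namely inclusions. These are what allow us to treat all norms at once.

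For a single set with large deficit, van Hintum and Keevash \cite{HK} developed a structure theory based on Freiman's theorem. They show for example that if $|(A+A)/2|\le(1+\de)|A|$ with $\de<1$, then some $A'\subset A$ has $|A'|\ge(1-\de)|A|$ and $|\co(A')|\le C(n,\de)|A|$. There the size of $A'$ is dimension-free, while the bound on its hull is not. When $A=B$ Theorem \ref{two} is trivial, so it does not overlap with that theory.

\subsection{Description of the proof}
We first intersect $A$ and $B$ with convex sets so as to minimize
\[
 \frac{|sA'+tB'|}{|A'|^{s+\l}\,|B'|^{t+\l}}\,,\qquad \l=\frac{st\,\e^2}{C_0}\,.
\]
Passing to a subset of minimal growth is an idea from Pl\"unnecke theory, see Petridis \cite{Petridis}. A similar preliminary trimming is used in \cite{FMP}. Here the exponents exceed the Brunn--Minkowski exponents by $\l$. This has two effects. By \eqref{BM}, the minimizers are large. And the {\it relative} volumes of their convex cuts satisfy a Brunn--Minkowski inequality in which the deficit has disappeared, at the price of the slightly worse exponents.

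Next we fix a direction and cut both sets by parallel hyperplanes, as in the Hadwiger--Ohmann proof of the Brunn--Minkowski inequality \cite{HO}. The new point is to make the upper cuts at unbalanced levels. We take a slightly smaller cap of $A'$ and a slightly larger cap of $B'$. Minimality then bounds the width of a slab of $A'$ by the width of a neighboring slab of $B'$.

One such inequality says little about the support functions, since caps of very small volume may still be wide. However, the loss caused by $\l$ is a fixed {\it power} of the volume of the cap. The slabs can therefore be chosen of constant length in the variable $\log\log(1/p)$, where $p$ is the relative volume of the cap. Integrating in this variable, we compare the two sets all the way to their supporting hyperplanes, and the errors do not accumulate. This is why the dimension plays no role.

\subsection{Organization of the paper}
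Section \ref{sec:red} contains the reduction to minimal pairs. In Section \ref{sec:comp} we compare the support functions of a minimal pair. The theorems and their corollaries are proved in Section \ref{sec:proofs}.

\section{Reduction to minimal pairs}\label{sec:red}

We fix $t\in(0,1)$ and $s=1-t$. The sets considered in this section and the next are $\sigma$-compact, so their Minkowski combinations are measurable.

\begin{defn}\label{def:min}
Let $\l>0$. A pair $(A,B)$ of bounded $\sigma$-compact sets of positive measure is {\it $\l$-minimal} if
\begin{equation}\label{minimal}
 \frac{|s(A\cap U)+t(B\cap V)|}{|sA+tB|}\ge\Big(\frac{|A\cap U|}{|A|}\Big)^{s+\l}\Big(\frac{|B\cap V|}{|B|}\Big)^{t+\l}
\end{equation}
for all open convex sets $U,V\subset\R^n$.
\end{defn}

\begin{prop}\label{prop:red}
Let $A,B$ be compact sets of positive measure, let $\l>0$, and set $K:=|sA+tB|/(|A|^s|B|^t)$. There are open convex sets $U,V$ such that $(A\cap U,B\cap V)$ is $\l$-minimal and
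\begin{equation}\label{size}
 |A\cap U|\,|B\cap V|\ge K^{-1/\l}\,|A|\,|B|\,.
\end{equation}
\end{prop}

\begin{proof}
Let $W$ be an open ball containing $A\cup B$. For open convex sets $U,V\subset W$ with $|A\cap U|>0$ and $|B\cap V|>0$, put
\[
 J(U,V):=\frac{|s(A\cap U)+t(B\cap V)|}{|A\cap U|^{s+\l}\,|B\cap V|^{t+\l}}\,.
\]
By \eqref{BM} we have $J(U,V)\ge(|A\cap U|\,|B\cap V|)^{-\l}$, whereas $J(W,W)=K\,(|A|\,|B|)^{-\l}$. Hence \eqref{size} holds whenever $J(U,V)\le J(W,W)$.

Let $(U_j,V_j)$ be a minimizing sequence with $J(U_j,V_j)\le J(W,W)$. By \eqref{size}, the volumes $|A\cap U_j|$ and $|B\cap V_j|$ are bounded away from zero. By Blaschke's selection theorem we may therefore assume that the closures of $U_j$ and $V_j$ converge in the Hausdorff distance to convex bodies. Let $U$ and $V$ be the interiors of these bodies. Then $1_{U_j}\to1_U$ pointwise outside the null set $\partial U$, and likewise for $V$. In particular
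\[
 |A\cap U_j|\to|A\cap U|\,,\qquad|B\cap V_j|\to|B\cap V|\,.
\]
Moreover, each point of $s(A\cap U)+t(B\cap V)$ belongs to $s(A\cap U_j)+t(B\cap V_j)$ for all large $j$. Fatou's lemma gives $J(U,V)\le\liminf_jJ(U_j,V_j)$. Thus $(U,V)$ is a minimizer, and it satisfies \eqref{size}.

Finally, let $U'$ and $V'$ be open and convex. If $A\cap U\cap U'$ or $B\cap V\cap V'$ is a null set, the inequality required in Definition \ref{def:min} is trivial. Otherwise it is a rearrangement of $J(U\cap U',V\cap V')\ge J(U,V)$.
\end{proof}

\section{Comparison of support functions for minimal pairs}\label{sec:comp}

For a bounded measurable set $A$ of positive measure, let $A^*$ be the support of the measure $1_A\,dx$. The goal of this section is the following result.

\begin{thm}\label{thm:comp}
Let $\e\in(0,1]$ and $\l=st\,\e^2/C_0$. If $(A,B)$ is $\l$-minimal, and $a$ and $b$ are the barycenters of $A$ and $B$, then
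\[
 h_{A^*}(u)-a\cdot u\le(1+\e)\,\big(h_{B^*}(u)-b\cdot u\big)\qquad\forall\,u\in S^{n-1}\,.
\]
\end{thm}

We begin with some notation. Given $u\in S^{n-1}$, define the quantile function of $A$ in the direction $u$ by
\[
 \a(p):=\inf\big\{\xi\in\R:|A\cap\{x\cdot u>\xi\}|\le p\,|A|\big\}\,,\qquad p\in(0,1)\,.
\]
It is bounded, non-increasing and right-continuous. Since hyperplanes are null sets,
\begin{equation}\label{caps}
 |A\cap\{x\cdot u>\a(p)\}|=p\,|A|\,,\qquad|A\cap\{x\cdot u<\a(p)\}|=(1-p)\,|A|\,.
\end{equation}
Let $m_{A,u}$ be the finite Borel measure on $(0,1)$ determined by
\[
 m_{A,u}\big((p,q]\big)=\a(p)-\a(q)\,,\qquad0<p<q<1\,.
\]
The right-hand side is the width of the slab between the caps of relative volumes $p$ and $q$. We need two elementary facts about this measure. First, $\a(0^+)=h_{A^*}(u)$ and $\int_0^1\a(q)\,dq=a\cdot u$, so by Fubini's theorem
\begin{equation}\label{supp}
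 h_{A^*}(u)-a\cdot u=\int_0^1m_{A,u}\big((0,q]\big)\,dq=\int_{(0,1)}(1-p)\,dm_{A,u}(p)\,.
\end{equation}
Second, the quantile function in the direction $-u$ equals $-\a(1-p)$ for all but countably many $p$. Therefore
\begin{equation}\label{reflect}
 m_{A,-u}\ \mbox{ is the image of $m_{A,u}$ under }\ p\mapsto1-p\,.
\end{equation}
We define $\b$ and $m_{B,u}$ in the same way for $B$.

In the next two lemmas we assume that
\begin{equation}\label{setting}
 0<\th\le\frac1{10}\,,\qquad\l=\frac{st\,\th^2}8\,,\qquad(A,B)\mbox{ is $\l$-minimal}\,,
\end{equation}
and we write $\th':=\th(1+\th)$. The first lemma is the only place where minimality is used.

\begin{lem}\label{lem:slab}
Assume \eqref{setting}. For every $u\in S^{n-1}$ and every $p\in(0,2/3]$,
\begin{equation}\label{slab}
 s\;m_{A,u}\big((p^{1+t\th},p]\big)\le t\;m_{B,u}\big((p,p^{1-s\th'}]\big)\,.
\end{equation}
\end{lem}

\begin{proof}
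Set $p_1:=p^{1+t\th}$ and $p_2:=p^{1-s\th'}$. If \eqref{slab} fails, then
\[
 s\,\a(p_1)+t\,\b(p_2)>s\,\a(p)+t\,\b(p)\,.
\]
Consequently the two subsets
\begin{align*}
 M_+&:=s\,\big(A\cap\{x\cdot u>\a(p_1)\}\big)+t\,\big(B\cap\{y\cdot u>\b(p_2)\}\big)\,,\\
 M_-&:=s\,\big(A\cap\{x\cdot u<\a(p)\}\big)+t\,\big(B\cap\{y\cdot u<\b(p)\}\big)
\end{align*}
of $sA+tB$ are disjoint. Applying \eqref{minimal} to each of them, and using \eqref{caps}, we find
\begin{equation}\label{contra}
 1\ge p_1^{s+\l}\,p_2^{t+\l}+(1-p)^{1+2\l}\,.
\end{equation}
Now $p_1^{s+\l}p_2^{t+\l}=p^\g$, where
\begin{align*}
 \g&=(s+\l)(1+t\th)+(t+\l)(1-s\th')\\
 &=1+2\l-st\,\th^2+\l\,(t\th-s\th')\le1-5\l\,,
\end{align*}
because $st\,\th^2=8\l$ and $t\th\le1$. Since $p\le2/3$ and $5\log(3/2)>2$, it follows that
\[
 p^\g\ge(3/2)^{5\l}\,p>(1+2\l)\,p\,.
\]
On the other hand, $(1-p)^{1+2\l}\ge1-(1+2\l)p$ by Bernoulli's inequality. The right-hand side of \eqref{contra} is thus larger than $1$, a contradiction.
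\end{proof}

We now average \eqref{slab} over $p$. For a continuous function $f:\R\to[0,\infty)$ we set
\[
 f_-(q):=\min_{[q,\,q+\th]}f\,,\qquad f_+(q):=\max_{[q-\th,\,q]}f\,.
\]

\begin{lem}\label{lem:avg}
Assume \eqref{setting}. If $f:\R\to[0,\infty)$ is continuous and vanishes on $[2/3,\infty)$, then for every $u\in S^{n-1}$
\begin{equation}\label{avg}
 \int f_-\,dm_{A,u}\le(1+5\th)\int f_+\,dm_{B,u}\,.
\end{equation}
\end{lem}

\begin{proof}
Consider the measure $d\omega(p):=dp/(p\log(1/p))$ on $(0,1)$. For $x\in(0,1)$ and $\g>1$, the interval $[x^\g,x)$ satisfies
\begin{equation}\label{omega}
 \omega\big([x^\g,x)\big)=\log\g\,,\qquad x-x^\g\le(\g-1)\,x\log\frac1x\le\frac{\g-1}e\,.
\end{equation}
Put $\g_1:=1+t\th$ and $\g_2:=1/(1-s\th')$. As $\th\le1/10$, both numbers are at most $1+2\th$. For $p,q\in(0,1)$ we have
\begin{align*}
 q\in(p^{1+t\th},p]\quad&\Longleftrightarrow\quad p\in[q,q^{1/\g_1})\,,\\
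 q\in(p,p^{1-s\th'}]\quad&\Longleftrightarrow\quad p\in[q^{\g_2},q)\,.
\end{align*}
By \eqref{omega}, the interval $[q,q^{1/\g_1})$ is contained in $[q,q+\th]$ and has $\omega$-measure $\log\g_1$. Similarly, $[q^{\g_2},q)$ is contained in $[q-\th,q]$ and has $\omega$-measure $\log\g_2$.

We multiply \eqref{slab} by $f(p)$, which makes the inequality valid for all $p\in(0,1)$, and integrate with respect to $\omega$. Tonelli's theorem then gives
\[
 s\,\log\g_1\int f_-\,dm_{A,u}\le t\,\log\g_2\int f_+\,dm_{B,u}\,.
\]
Finally,
\[
 \log\g_1\ge\frac{t\th}{1+\th}\,,\qquad\log\g_2\le\g_2-1=s\th'\g_2\le s\th\,(1+\th)(1+2\th)\,.
\]
Hence $t\log\g_2/(s\log\g_1)\le(1+\th)^2(1+2\th)\le1+5\th$, and \eqref{avg} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Set $\th:=\e/100$, so that \eqref{setting} holds. We split the weight $1-p$ in \eqref{supp} into two parts, to be treated in the directions $u$ and $-u$ respectively. For $p\ge0$ let
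\[
 f(p):=\max\big\{0,\,\min\{1-p,\,2-4p\}\big\}\,,\qquad g(p):=\max\big\{0,\,\min\{p,\,2-3p\}\big\}\,,
\]
and extend both functions continuously to $(-\infty,0]$ by constants. They vanish on $[2/3,\infty)$. Checking separately the ranges $[0,1/3]$, $[1/3,1/2]$ and $[1/2,1]$, we see that
\begin{equation}\label{split}
 f(p)+g(1-p)=1-p\qquad\forall\,p\in[0,1]\,.
\end{equation}

The function $f$ is $4$-Lipschitz and vanishes on $[1/2,\infty)$. Therefore, for $q\in(0,1)$,
\[
 |f_\pm(q)-f(q)|\le4\th\,1_{\{q\le3/5\}}\le10\,\th\,(1-q)\,.
\]
The function $g$ is $3$-Lipschitz and non-decreasing on $(-\infty,1/2]$. In particular $g_-(q)=g_+(q)=g(q)$ for $q\le2/5$, and so, for $q\in(0,1)$,
\[
 |g_\pm(q)-g(q)|\le3\th\,1_{\{q\ge2/5\}}\le10\,\th\,q\,.
\]
Combining these two bounds with \eqref{split} we obtain, for $q\in(0,1)$,
\begin{equation}\label{weights}
\begin{split}
 f_-(q)+g_-(1-q)&\ge(1-20\th)(1-q)\,,\\
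 f_+(q)+g_+(1-q)&\le(1+20\th)(1-q)\,.
\end{split}
\end{equation}

We apply Lemma \ref{lem:avg} to $f$ in the direction $u$ and to $g$ in the direction $-u$, and add the two inequalities. In view of \eqref{reflect} and \eqref{weights}, the result is
\[
 (1-20\th)\int(1-q)\,dm_{A,u}(q)\le(1+5\th)(1+20\th)\int(1-q)\,dm_{B,u}(q)\,.
\]
Since $(1+\e/20)(1+\e/5)\le(1+\e)(1-\e/5)$ for $\e\in(0,1]$, the conclusion follows from \eqref{supp}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\l:=st\,\e^2/C_0$, and let $U$ and $V$ be given by Proposition \ref{prop:red}. Define
\[
 A':=(A\cap U)^*\,,\qquad B':=(B\cap V)^*\,.
\]
The set $A'$ is compact and contained in $A\cap\overline U$, and it contains almost every point of $A\cap U$. As $|\partial U|=0$, it agrees with $A\cap U$ up to a null set. The same holds for $B'$. Thus \eqref{large} is a restatement of \eqref{size}.

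Theorem \ref{thm:comp}, applied to $(A\cap U,B\cap V)$, shows that the support function of $\co(A')-a$ is at most $1+\e$ times that of $\co(B')-b$. This is the second inclusion in \eqref{hulls}. Definition \ref{def:min} and the value of $\l$ do not change when the two sets are exchanged together with their weights $s$ and $t$. The same theorem therefore gives the first inclusion as well.
\end{proof}

\begin{rem}
The only properties of Lebesgue measure used so far are \eqref{BM} and the fact that it has a locally bounded density. By the Pr\'ekopa--Leindler inequality, Theorem \ref{two} thus holds, with the same constant, for every measure on $\R^n$ with a log-concave density.
\end{rem}

The remaining statements are all deduced from the following proposition.

\begin{prop}\label{prop:Q}
Let $F$ be measurable with $0<|F|<\infty$, and let $B$ be a compact set of positive measure contained in a translate of a convex body $D$. Then, for all $t\in(0,1)$ and $\e\in(0,1]$,
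\[
 Q_F\big((1+\e)D\big)\ge\exp\Big(-\frac{C_0}{\e^2}\,\Delta_t(F,B)\Big)\,.
\]
\end{prop}

\begin{proof}
Suppose first that $F$ is compact, and let $F'\subset F$ and $B'\subset B$ be given by Theorem \ref{two}. By \eqref{hulls}, $F'$ lies in a translate of $(1+\e)\co(B')$, hence in a translate of $(1+\e)D$. Since $|B'|\le|B|$, the claim follows from \eqref{large}.

In general, choose compact sets $F_j\subset F$ with $|F_j|\to|F|$. Then
\[
 \limsup_{j\to\infty}\Delta_t(F_j,B)\le\Delta_t(F,B)\,,\qquad|F|\,Q_F\big((1+\e)D\big)\ge|F_j|\,Q_{F_j}\big((1+\e)D\big)\,,
\]
and we let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{prop:Q} with $F=E$, $D=B$ and $t=r/(1+r)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
If $F\subset E$ is measurable and $|F|\ge\eta|E|$, then $\Delta_{1/2}(F,B)\le4\log(K/\sqrt\eta)$. By Proposition \ref{prop:Q}, some translate of $(1+\e)B$ contains a subset of $F$ of volume at least
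\[
 \big(K/\sqrt\eta\big)^{-4C_0/\e^2}\,\eta\,|E|\ge(K/\eta)^{-4C_0/\e^2}\,|E|\,.
\]
Starting from $F=E$, we remove such a translate as long as the remaining volume is at least $\eta|E|$. The removed parts are disjoint, so there are at most $(K/\eta)^{4C_0/\e^2}$ steps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wulff}]
If $E$ is bounded and smooth, then $|E+rB|=|E|+r\,P_B(E)+o(r)$ as $r\to0^+$. Hence $\de_r(E,B)\to P_B(E)/|E|-n$, and we pass to the limit in \eqref{main ineq}.

In general there are bounded smooth sets $E_j$ with $|E_j\Delta E|\to0$ whose perimeters converge to that of $E$. By Reshetnyak's continuity theorem, $P_B(E_j)\to P_B(E)$ (see \cite{Maggi} for both facts). After dilating $E_j$ by factors tending to $1$, we may assume that $|E_j|=|B|$. Since $Q_{E_j}((1+\e)B)\to Q_E((1+\e)B)$, the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norms}]
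Choose $y$ such that $B_0:=B\cap(y+D)$ has volume $Q_B(D)\,|B|$. Then $\Delta_{1/2}(A,B_0)\le2\log(K^2/Q_B(D))$, and \eqref{Qcomp} follows from Proposition \ref{prop:Q} applied to $A$ and $B_0$.

For \eqref{normcomp} we use the small ball estimate of Lata\l a \cite{Latala}, combined with Borell's lemma \cite{Borell}. It states that, with a universal constant $C_1$, every log-concave random vector $Z$ and every norm satisfy
\begin{equation}\label{smallball}
 \mathbb P\big(\|Z\|\le\tau\,\mathbb E\|Z\|\big)\le C_1\tau\qquad\forall\,\tau>0\,.
\end{equation}
Let $X$ and $Y$ be uniformly distributed in $A$ and $B$, and set $M:=\mathbb E\|Y\|$ and $D:=\{y:\|y\|\le2M\}$. Markov's inequality gives $Q_B(D)\ge1/2$. By \eqref{Qcomp} with $\e=1$, there is $x\in\R^n$ such that
\[
 \mathbb P\big(\|X-x\|\le4M\big)\ge(2K^2)^{-2C_0}\,.
\]
Applying \eqref{smallball} to $Z=X-x$, we get $\mathbb E\|X-x\|\le4C_1(2K^2)^{2C_0}M$. As $\mathbb EX=0$, we also have $\|x\|\le\mathbb E\|X-x\|$. Therefore $\mathbb E\|X\|\le8C_1(2K^2)^{2C_0}M$, which implies \eqref{normcomp} because $K\ge1$.
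\end{proof}

\end{document}
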